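\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
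\newtheorem{set}[theorem]{Setting}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2}}

\title[The degree of the Beauville--Bogomolov cover]{The degree of the Beauville--Bogomolov cover\\ of a K\"ahler Calabi--Yau variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a numerically $K$-trivial compact K\"ahler variety of dimension $n$ with log terminal singularities acquires its Beauville--Bogomolov decomposition on a Galois quasi-\'etale cover of degree at most $2^{C2^n}$, where $C$ is an absolute constant. This is optimal up to the value of $C$. The main step is a bound of the same size for finite abelian groups acting on the irreducible factors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

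\section{Introduction}

The Beauville--Bogomolov theorem \cite{Bea83} describes compact K\"ahler manifolds with $c_1=0$, up to a finite \'etale cover, as products of three kinds of factors. It was extended to projective varieties with log terminal singularities in \cite{Dru18,GGK19,HP19}. Bakker--Guenancia--Lehn \cite[Theorem~A]{BGL22} then proved that every numerically $K$-trivial compact K\"ahler variety with log terminal singularities has a quasi-\'etale cover which is a product of a torus and of irreducible Calabi--Yau and symplectic varieties. These theorems give no control on the degree of the cover.

Our main result determines how fast this degree has to grow with the dimension.

\begin{bigthm}\label{thm:A}
There is an absolute constant $C$ with the following property. Every numerically $K$-trivial compact K\"ahler variety $X$ of dimension $n$ with log terminal singularities has a Galois quasi-\'etale cover
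\[
T\times\prod_iY_i\times\prod_jZ_j\longrightarrow X\qquad\text{of degree at most }\ 2^{C2^n},
\]
with $T$ a complex torus, each $Y_i$ irreducible Calabi--Yau, and each $Z_j$ irreducible holomorphic symplectic.

Conversely, for every $n\ge2$ there is a projective $X$ for which every quasi-\'etale cover of this form has degree at least $2^{2^{n-1}}$.
\end{bigthm}

We use the terminology of \cite[Definition~1.1]{BGL22}. Thus a compact K\"ahler variety with rational singularities is \emph{irreducible Calabi--Yau} (ICY), respectively \emph{irreducible holomorphic symplectic} (IHS), if on each of its quasi-\'etale covers a volume form, respectively a symplectic form, generates the algebra of reflexive forms. We count elliptic curves as tori, so these varieties have dimension at least two.

The degree of the cover is a multiple of the index of $X$, that is, of the order of $K_X$. For projective $X$, the index was recently shown to be bounded in terms of $n$ \cite[Theorem~1.2]{OAI26a}; see also \cite{OAI26b,UI26}. Esser--Totaro--Wang \cite{ETW22} had constructed varieties of doubly exponential index, and the second half of Theorem~\ref{thm:A} comes from a well-known example of this kind. The first half gives in particular an index bound of the optimal order.

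The index alone does not control the degree. If a finite abelian group acts on an irreducible factor $Y$ preserving the volume form, and on a torus $T$ by translations, then the quotient of $T\times Y$ has index one. We therefore have to bound all such groups.

\begin{bigthm}\label{thm:B}
There is an absolute constant $C$ such that, for every ICY or IHS variety $V$ of dimension $n$, finite abelian subgroups of $\Aut(V)$ have order at most $2^{C2^n}$, and arbitrary finite subgroups have order at most $2^{Cn2^n}$.
\end{bigthm}

Fu--Guo--Song--Wang \cite{FGSW26} proved that $\pi_1(V^{\rm reg})$ is finite for projective $V$, and Theorem~\ref{thm:B} bounds its order. We do not know whether the factor $n$ in the second bound can be removed; it plays no role in Theorem~\ref{thm:A}. We have not tried to optimize $C$.

Here is the strategy for an abelian group $G$. Algebraic approximation \cite[Theorem~B]{BGL22} reduces us to projective $V$. We polarize $V$ by a big $G$-invariant Weil divisor of \emph{minimal degree}, and we study the cone over its ample model. The order of $G$ is a ratio of volumes, and the volume of the cone is comparable to the product of its successive minima in the sense of Ambro--Ito \cite{AI20}. The minimality of the divisor controls the last of these minima. A Wronskian argument shows that the first one is essentially bounded by the Seshadri constant of the quotient by $G$. Finally, a large gap between two consecutive minima produces a fibration whose fibers have very small log canonical class. Bounding the gaps by induction leads to the recursion that defines Sylvester's sequence, and hence to the double exponential.

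Several ideas are borrowed. That gaps produce fibrations goes back to Ein--K\"uchle--Lazarsfeld, Nakamaye and Hwang--Keum; see \cite{EKL95,HK03,AI20,Bal23}. The use of diagonal quotients of self-products, of section counts along the diagonal, and of jet determinants to bound Seshadri constants comes from the work of OpenAI on abundance and on indices \cite{OAI26a,OAI26b,OAI26c}. Versions with ordinary Wronskians on a $\PP^1$-bundle over $X\times X$ appear in \cite{JE26,LA26}, and related determinants in \cite{Xu26}. We prove the quantitative statements we need from scratch. No theorem of these recent papers is used, nor is any boundedness theorem.

\subsection*{Outline}
\begin{itemize}
\item Section~\ref{sec:minima}. We recall successive minima and construct the fibration attached to a gap.
\item Section~\ref{sec:leaves}. We bound the log canonical class of its fibers, and we estimate Seshadri constants of pairs with big boundary.
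\item Section~\ref{sec:cones}. We bound the successive minima of a cone and solve the recursion.
\item Section~\ref{sec:groups}. We prove Theorem~\ref{thm:B}.
\item Section~\ref{sec:proof}. We prove Theorem~\ref{thm:A}.
\end{itemize}

\subsection*{Notation and Conventions}
A \emph{polarization} is an ample $\Q$-Cartier $\Q$-divisor on a normal complex projective variety. The integer $m$ is always sufficiently divisible, the parameters $e$ and $R$ are rational, and we often omit pullbacks. For Weil $\Q$-divisors, $D\le D'$ means that $D'-D$ is pseudoeffective, i.e.\ becomes $\Q$-effective after adding any polarization. A point is \emph{very general} if it is generic over a countable algebraically closed field $k_0$ over which the data are defined. Any two such points are conjugate over $k_0$.

We write $a\lesssim b$ if $a\le2^{p(n)}b$, where $n$ is the dimension under consideration and $p$ is a universal polynomial. The hypothesis $a\ll b$ means that $2^{p(n)}a\le b$ for a sufficiently large universal polynomial $p$. Each statement has its own polynomials, fixed once and for all. Note that a product of $O(n)$ instances of such an estimate is again such an estimate.

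\section{Successive minima and their fibrations}\label{sec:minima}

Most of this section is contained in \cite{EKL95,AI20}. We include the short proofs because we need the constants.

Let $L$ be a polarization on a variety $X$ of dimension $d$ and let $x\in X$ be very general. Denote by $B_r(x)$ the common zero locus of all $s\in H^0(X,mL)$ with $\ord_xs>rm$, for all $m$. The \emph{successive minima} of $L$ are
\[
\lambda_k=\lambda_k(L):=\min\{r\ge0\mid\dim_xB_r(x)\ge k\},\qquad1\le k\le d.
\]
They are positive and nondecreasing in $k$. We put $\lambda_0=0$, $\lambda_{d+1}=\infty$, $\eps(L)=\lambda_1$ and $\tau(L)=\lambda_d$. Thus $\tau(L)$ is the pseudoeffective threshold of $L$ on the blowup of $x$. Let $I_m\subset\Sym^\bullet\Omega_{X,x}$ be the span of the initial forms at $x$ of the sections of $mL$.

\begin{lemma}\label{lem:diff}
The space $I_m$ is stable under partial derivatives. If $F$ is a component of $B_r(x)$ through $x$, then $\ord_Fs\ge\ord_xs-rm$ for all $s\in H^0(X,mL)$.
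\end{lemma}

\begin{proof}
As $x$ is very general, a section of order $j$ at $x$ extends to a holomorphic family of sections $s_u$, for $u$ near $x$, with $\ord_us_u\ge j$. The section $\partial_u^\beta s_u$ has order at least $j-|\beta|$ at $u$. Up to sign, its term of this degree is the $\beta$-th derivative of the term of degree $j$ of $s_u$. This gives the first claim.

Spread $F$ out to a family $F_u\ni u$. The derivatives with $|\beta|<j-rm$ vanish on the total space of this family. The total space dominates $X$, so at a general point its normal space is spanned by the $u$-directions. Hence $(s_u)$ vanishes along it to order at least $j-rm$. Now restrict to $u=x$.
\end{proof}

\begin{lemma}\label{lem:box}
The following hold.
\begin{enumerate}
\item If $W\ni x$ is a subvariety of dimension $k$, then $L^k\cdot W\ge\lambda_1\cdots\lambda_k\mult_xW$.
\item There is a basis $v_1,\dots,v_d$ of $T_xX$ with $v_i$ in the tangent cone of $B_{\lambda_i}(x)$. In the dual coordinates $z_i$, every element of $I_m$ has degree at most $m\lambda_i$ in $z_i$. In particular $L^d\le d!\,\lambda_1\cdots\lambda_d$, and $\eps(L)$ is the Seshadri constant of $L$ at $x$.
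\item For $e>0$, the $em$-jets at $x$ of the sections of $mL$ span a space of dimension at least
\[
(1-o(1))\,\frac{m^d}{d!\,d^d}\prod_{i=1}^d\min(e,\lambda_i).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $r<\lambda_k$ there is an effective $D\sim_\Q L$ with $\mult_xD>r$ which does not contain $W$. The cycle $D\cdot W$ has multiplicity at least $r\mult_xW$ at $x$, and we conclude by induction on $k$.

(2) The basis exists because the $i$-th tangent cone has dimension at least $i$. All forms in $I_m$ of degree greater than $m\lambda_i$ vanish at $v_i$. If some form involved a monomial $z^\beta$ with $\beta_i>m\lambda_i$, then differentiating away the other variables would give a form of degree $\beta_i$ not vanishing at $v_i$. The volume bound follows by counting monomials. The Seshadri constant is at least $\lambda_1$ by (1), and at most $\lambda_1$ by its description through separation of jets \cite[Theorem~5.1.17]{Laz04}.

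(3) Fix a monomial order. By Lemma~\ref{lem:diff}, the set of leading monomials of $I_m$ is closed under division. It lies in the box with sides $m\lambda_i$, where its density is at least $(1-o(1))/d!$ by (1). The density of such a set does not decrease when a side of the box is shortened. Shorten the sides to $m\min(e,\lambda_i)/d$.
\end{proof}

In particular, a subvariety $W$ of dimension $k$ through a very general point satisfies
\begin{equation}\label{eq:degree}
L^k\cdot W\ge\eps(L)^k\qquad\text{and}\qquad L^k\cdot W\ge\frac{L^d}{d!\,\tau(L)^{d-k}}.
\end{equation}

By a \emph{fibration} we mean a dominant rational map $X\dashrightarrow Q$ with irreducible general fiber. Its \emph{leaf} is a very general fiber $F$ of the normalized graph. It is normal, and $F\to X$ is finite and birational onto its image.

\begin{lemma}\label{lem:gap}
Suppose that $\lambda_{k+1}>2\lambda_k$. Then there is a fibration whose fiber through $x$ has dimension $k$ and agrees with $B_{\lambda_k}(x)$ near $x$. Its leaf satisfies
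\[
L^k\cdot F\lesssim\lambda_1\cdots\lambda_k\qquad\text{and}\qquad\lambda_i(L|_F)\lesssim\lambda_i\quad(1\le i\le k).
\]
\end{lemma}

\begin{proof}
The cases $k=0$ and $k=d$ are immediate. Let $r=\lambda_k$ and let $F$ be a $k$-dimensional component of $B_r(x)$ through $x$. It is also a component of $B_{2r}(x)$. A very general point $y$ of $F$ is very general in $X$, and $B_r(y)\subset B_{2r}(x)$ by Lemma~\ref{lem:diff}. Hence $B_r(y)=F$ near $y$. By conjugacy, $B_r(x)$ has a unique component $F(x)$ through $x$, and we have just seen that $F(y)=F(x)$. So $x\mapsto F(x)$ defines the fibration, with values in a Chow variety.

Repeat the proof of Lemma~\ref{lem:box}(1) with multiplicities along $F$ in place of multiplicities at $x$. By Lemma~\ref{lem:diff} this gives $L^d\ge(L^k\cdot F)\prod_{i>k}(\lambda_i-r)$, and so $L^k\cdot F\le2^dd!\,\lambda_1\cdots\lambda_k$. Restricting sections shows that $\lambda_i(L|_F)\ge\lambda_i$. Since the product of the $\lambda_i(L|_F)$ is at most $L^k\cdot F$, we get $\lambda_i(L|_F)\le2^dd!\,\lambda_i$.
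\end{proof}

The fibration is intrinsic, so it is preserved by all automorphisms of $(X,L)$.

\section{Adjunction along the leaves}\label{sec:leaves}

\subsection{Orbifolds}
An \emph{orbifold} is a pair $(X,\Delta)$ where $X$ is normal and projective and the coefficients of $\Delta$ are $1$ or of the form $1-1/a$ with $a$ a positive integer. Nothing is assumed about the singularities. On a log resolution $\wt X$, let $\wt\Delta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor, and set $\wt K=\wt K_X:=K_{\wt X}+\wt\Delta$. The orbifold is \emph{pseudoeffective}, respectively \emph{of general type}, if $\wt K$ is pseudoeffective, respectively big. This does not depend on the resolution.

The leaf $F$ of a fibration is again an orbifold: we let $\Delta_F$ be the restriction to $F$ of the strict transform of $\Delta$ plus the reduced exceptional divisor of the normalized graph. Any divisor of $F$ mapping into a fixed subset of codimension two of $X$ thus has coefficient one. On a resolution dominating the graph, $\wt K_X$ restricts to $\wt K_F$. Hence both properties above pass to leaves.

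For a log smooth orbifold, $\Omega$ denotes the cotangent bundle of the associated root stack with logarithmic poles along $\lfloor\Delta\rfloor$. The corresponding jet bundles $J^k$ have graded pieces $\Sym^j\Omega$ for $j\le k$. Slopes are computed after pulling back to a smooth Kawamata cover. We use the following results.

\begin{theorem}\label{thm:slopes}
Let $(X,\Delta)$ be a log smooth pseudoeffective orbifold and let $\alpha$ be a movable curve class on $X$.
\begin{enumerate}
\item Every quotient of $\Omega$ has nonnegative $\alpha$-degree \cite[Theorem~1.3]{CP19}. In particular $\mu_{\max}(\Omega)\le(K_X+\Delta)\cdot\alpha$.
\item Harder--Narasimhan filtrations exist for $\alpha$, and $\mu_{\max}$ is additive under tensor products modulo torsion \cite{GKP16b}.
\item A divisor is pseudoeffective if it is nonnegative on all such $\alpha$ \cite{BDPP13}.
\end{enumerate}
\end{theorem}

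Given a fibration, let $N\subset\Omega$ be the saturated subsheaf generically spanned by forms from the base, and put $K_\sF:=c_1(\Omega/N)$. This is the canonical class of the foliation $\sF$ tangent to the fibers, plus the horizontal part of the boundary.

\subsection{The canonical class of the leaves}

\begin{proposition}\label{prop:foliation}
Let $L$ be a polarization on $X$ with $\lambda_k\ll R\le\lambda_{k+1}$, where $0<k<d=\dim X$. Consider any log smooth orbifold with pseudoeffective canonical class $\wt K$ and a generically finite surjective morphism to $X$. Then the pullback of the fibration of Lemma~\ref{lem:gap} satisfies $K_\sF\lesssim\wt K+L/R$.
\end{proposition}

\begin{proof}
Fix a movable class $\alpha$ and identify divisors with their $\alpha$-degrees. Let $N''=N/N'$ be the last Harder--Narasimhan quotient of $N$. We have $c_1(N)=\wt K-K_\sF$, so Theorem~\ref{thm:slopes} gives $K_\sF\ge0$ and
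\[
\mu_{\max}(N')\le\wt K,\qquad\mu_{\max}(N'')\le\wt K-K_\sF/d,\qquad\mu_{\max}(\Omega/N)\le K_\sF.
\]
Let $\mathcal J\subset J^{Rm}(mL)$ be the subsheaf generated by $H^0(X,mL)$. Its degree is nonnegative. Filter it by order, and then by means of $N'\subset N\subset\Omega$. In codimension one, the graded pieces are subsheaves of
\[
\Sym^aN'\otimes\Sym^bN''\otimes\Sym^c(\Omega/N)\otimes\sO(mL),\qquad a+b+c\le Rm,
\]
so their slopes are at most $mL+Rm\wt K-(b/d-c)K_\sF$.

At a very general point, the vectors $v_1,\dots,v_k$ of Lemma~\ref{lem:box}(2) span $\sF$. Hence the third factor involves only monomials of degree at most $m\lambda_i$ in $z_i$, for $i\le k$. In particular $c\le dm\lambda_k$. Moreover, the pieces with $b<\theta Rm$ have total rank at most $(\theta+o(1))m^dR^{d-k}\lambda_1\cdots\lambda_k$. For $\theta=1/(3\,d!\,d^d)$ and large $m$, this is less than half the rank of $\mathcal J$, by Lemma~\ref{lem:box}(3). Averaging the slopes gives
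\[
0\le L+R\wt K-\Big(\frac{\theta R}{2d}-d\lambda_k\Big)K_\sF.
\]
Since $\lambda_k\ll R$ and $\alpha$ is arbitrary, the claim follows.
\end{proof}

The next lemma is a form of adjunction for algebraically integrable foliations; compare \cite{AD13,ACSS21}.

\begin{lemma}\label{lem:adjunction}
Let $(X,\Delta)$ be an orbifold with a fibration, and let $L$ be a polarization with $K_X+\Delta\le L$. If $K_\sF\le c(\wt K+L)$ on every log resolution, then $K_F+\Delta_F\le3cL|_F$.
\end{lemma}

\begin{proof}
Write $2L\sim_\Q K_X+\Delta+\Theta$ with $\Theta$ effective. A dlt blowup of $(X,\Delta+\Theta)$ is $\Q$-factorial and extracts only divisors of discrepancy at most $-1$, see \cite{FH23}. Give these divisors coefficient one. The canonical class of the resulting orbifold is at most $2L$, so $K_\sF\le3cL$ there. The desired inequality is preserved under pushforward. It is therefore enough to show that $K_F+\Delta_F\le K_\sF|_F$ when $X$ is $\Q$-factorial, and for this we may assume $\Delta=0$.

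Let $g:X'\to X$ be the normalized graph and write $g^*K_\sF=K_{\sF'}+\sum c_EE$. We must show $c_E\ge1$ for every horizontal exceptional divisor $E$. This is local on $X$. On a quasi-\'etale cover, $c_E-1$ is multiplied by a ramification index, so we may assume that $\det\sF$ has a generator.

Let $k=\dim F$. Since $g$ is finite on the fibers, there are functions $u_1,\dots,u_{k-1}$ on $X$ which are coordinates on the fibers of $E\to Q$ at a general point. Contracting the generator with $du_1\wedge\dots\wedge du_{k-1}$ gives a derivation $\xi$ of $\sO_X$. Near a general point of $E=\{z=0\}$ it is a unit times $z^{c_E}\partial_z$.

Suppose that $c_E\le0$. Then $\xi$ lowers every positive order of vanishing along $E$ by exactly $1-c_E$. As $\xi$ preserves $\sO_X$, all values of $\ord_E$ on $\sO_X$ are divisible by $1-c_E$. These values generate $\mathbb Z$, so $c_E=0$. Thus $\xi$ lifts to a vector field transverse to $E$. The map $g$ commutes with the local flows, and it has fibers of positive dimension along $E$. It therefore has such fibers on an open set, which is absurd.
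\end{proof}

Combining the last two results, with $L/R$ in place of $L$ in the lemma, we obtain:

\begin{corollary}\label{cor:leaf}
Let $(X,\Delta)$ be a pseudoeffective orbifold and $L$ a polarization with $K_X+\Delta\le L/R$ and $\lambda_k\ll R\le\lambda_{k+1}$. Then the leaf of Lemma~\ref{lem:gap} satisfies $K_F+\Delta_F\lesssim L|_F/R$.\qed
\end{corollary}

\subsection{Pairs with big boundary}

\begin{definition}
Let $\delta_k$ be the largest number in $[0,1]$ such that $\eps(L)\ge\delta_k$ whenever $L$ is a polarization on an orbifold $(X,\Delta)$ of general type with $1\le\dim X\le k$ and $K_X+\Delta\le L$. In particular $\delta_0=1$. We put $\Pi_k=\delta_0\cdots\delta_k$ and $\Pi_{-1}=1$.
\end{definition}

\begin{proposition}\label{prop:boundary}
Let $(X,\Delta)$ be an orbifold of general type of dimension $d$ such that $\wt\Delta$ is reduced and big. If $L$ is a polarization with $K_X+\Delta\le L$, then $\eps(L)\gtrsim\delta_{d-1}$.
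\end{proposition}

\begin{proof}
For $d=1$ we have $\deg L\ge1$. Assume that $d\ge2$ and $\delta_{d-1}>0$.

\step{1}{For some integer $l\lesssim1/\delta_{d-1}$, the image of $|l\wt K|$ has dimension at least $d-1$.}
Choose a general effective polarization $H$ on $\wt X$ such that $\wt K-2H$ is big and $(\wt X,\wt\Delta+H)$ is dlt. No big divisor is supported on the negative part of a divisorial Zariski decomposition \cite{Bou04}. So some component $S$ of $\wt\Delta$ does not occur in the negative part of $\wt K-2H$. Consequently $\wt K\sim_\Q H+E$ with $E$ effective and not containing $S$.

By \cite{BCHM10}, the pair $(\wt X,\wt\Delta+H)$ has a $\Q$-factorial dlt minimal model $(X',\Delta'+H')$. The divisor $B=K_{X'}+\Delta'+H'$ is nef and big, and $S$ survives as a normal divisor $S'$. By adjunction, $(K_{X'}+\Delta')|_{S'}$ is the canonical class of a log canonical orifold structure on $S'$. It is at most $B|_{S'}$, and it is big because it is equivalent to $(H'+E')|_{S'}$. Applying the definition of $\delta_{d-1}$ to small ample perturbations, we see that $B|_{S'}$ has Seshadri constant at least $\delta_{d-1}$ at very general points.

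On a sufficiently high common log resolution $\wh X$ we have $2\wt K\sim_\Q B+\Theta$, where $\Theta$ is effective and does not contain the strict transform $\wh S$. Let $a=\lfloor d/\delta_{d-1}\rfloor+1$ and
\[
D=K_{\wh X}+\wh S+2a\wt K-\lfloor a\Theta\rfloor\sim_\Q K_{\wh X}+\wh S+\{a\Theta\}+aB.
\]
By Kawamata--Viehweg vanishing on the blowup of a very general point of $\wh S$, the divisor $D|_{\wh S}$ separates $1$-jets there. By the same theorem on $\wh X$, its sections extend to $\wh X$. They push forward to sections of $(2a+1)\wt K$, so we can take $l=2a+1$.

\step{2}{Conclusion.}
Choose sections $s_0,\dots,s_{d-1}$ of $l\wt K$ defining a dominant map to $\PP^{d-1}$. Its Stein factorization is a fibration whose leaf $F$ is a curve. The form $\bigwedge_id\log(s_i/s_0)$ shows that $K_\sF\le(1+dl)\wt K$ on every log resolution. Since $(F,\Delta_F)$ is of general type and $\Delta_F$ is reduced, Lemma~\ref{lem:adjunction} gives $1\le3(1+dl)L\cdot F$.

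Let $x$ be very general. The fiber through $x$ is smooth at $x$. For any other curve $\Gamma\ni x$, some linear combination of the $s_i$ vanishes at $x$ but not on $\Gamma$, whence $2lL\cdot\Gamma\ge\mult_x\Gamma$. Therefore $\eps(L)\ge1/(3+3dl)$.
\end{proof}

\section{Successive minima of cones}\label{sec:cones}

In this section we compare a polarized orbifold with the cone over an abelian cover of it. Case (I) below drives the induction, and case (II) is the one needed for Theorem~\ref{thm:B}.

\begin{set}\label{setting}
Let $(X,\Delta)$ be an orbifold of dimension $n\ge1$ with a polarization $A$, and let $\rho:X_1\to X$ be a normal Galois cover with finite abelian group $G$. Assume one of the following.
\begin{enumerate}
\item[(I)] The orbifold is of general type, $G$ is trivial, and $A-\Delta$ is integral away from $\lfloor\Delta\rfloor$.
\item[(II)] The variety $X_1$ is not uniruled. Away from $\lfloor\Delta\rfloor$, the divisor $\rho^*A$ is integral and $\Delta$ is the orbifold branch divisor of $\rho$.
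\end{enumerate}
\end{set}

In both cases $(X,\Delta)$ is pseudoeffective. The setting passes to the leaf $F$ of any fibration on $X$, with $X_1$ replaced by the normalization of a component of its pullback to $F$.

\subsection{The cone and its diagonal quotient}
Let $\sX$ be the root stack of a log resolution $(\wt X,\wt\Delta)$, where we also extract sufficiently divisible roots along $\lfloor\wt\Delta\rfloor$. The latter does not affect $\Omega$. On $\sX$, the cover $\rho$ becomes a $G$-torsor and $A$ becomes a line bundle. Together they define a torsor $\sY\to\sX$ under $\wh G=G\times\Gm$. The functions of weight $i$ on $\sY$ form the space $U_i=H^0(X_1,\lfloor i\rho^*A\rfloor)$. We define polarized varieties $(Y,M)$, $(Z,P)$ and $(Z_0,P_0)$ by
\begin{gather*}
H^0(Y,mM)=\bigoplus_{m\le i\le2m}U_i,\qquad H^0(Z,mP)=\bigoplus_{m\le i\le2m}(U_i\otimes U_{3m-i})^G,\\
H^0(Z_0,mP_0)=(U_m\otimes U_m)^G.
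\end{gather*}
Thus $Z_0=(X_1\times X_1)/G$, while $Y\to X_1$ and $Z\to Z_0$ are Seifert $\Gm$-bundles compactified by two sections. Write $\pi:Y\to X$ and $p_1,p_2:Z\to X$ for the projections, which are equidimensional. The following properties can be read off from the section rings.
\begin{itemize}
\item The divisors $M-\pi^*A$ and $P-p_1^*A-p_2^*A$ are nef.
\item The general fiber of $Y\to X_1$ has $M$-degree one. In particular $\eps(M)\le1$.
\item The general fiber of each $p_i$, polarized by $P$, is $(Y,M)$.
\item We have $M^{n+1}\ge|G|A^n$ and $P_0^{2n}\ge|G|(A^n)^2$.
\end{itemize}

Remove from $X$ the divisor $\lfloor\Delta\rfloor$ and a suitable subset of codimension two. The part of $\sY$ over the rest is a smooth variety $Y^\circ\subset Y$, since the isotropy groups act faithfully on the torsor. The diagonal action of $\wh G$ on $Y^\circ\times Y^\circ$ is free in codimension one. Let $Z^\circ\subset Z$ be the quotient of the free locus. We let $\Delta_Y$ and $\Delta_Z$ be the reduced divisorial parts of $Y\setminus Y^\circ$ and $Z\setminus Z^\circ$. Wedging forms with the invariant form $dt/t$ of $\Gm$ gives
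\begin{equation}\label{eq:crepant}
K_Y+\Delta_Y\sim_\Q\pi^*(K_X+\Delta),\qquad\wt K_Y\ge\pi^*\wt K_X,
\end{equation}
and likewise for $Z\to X\times X$. In particular both orbifolds are pseudoeffective.

\begin{lemma}\label{lem:wronskian}
In Setting~\ref{setting}, suppose that $K_X+\Delta\le A/R$ and $\tau(A)\le e\le R/(2n+6)$. Then
\[
\prod_{i=1}^{2n+1}\min(e,\lambda_i(P))\lesssim e^{n+1}A^n\qquad\text{and}\qquad\prod_{i=1}^{2n}\min(e,\lambda_i(P_0))\lesssim e^nA^n.
\]
\end{lemma}

\begin{proof}
We regard sections of $mP$ as functions on $\sY\times\sY$. Put $k=em$ and $j_0=(2n+6)k$. Let $h$ be the dimension of the space of their $k$-jets at a general point. Let $h'$ be the codimension of the space of sections vanishing to order at least $j_0$ along the diagonal. By Lemma~\ref{lem:box}(3), the first inequality follows from the next two steps.

\step{1}{For large $m$ we have $h'\lesssim m^{2n+1}e^{n+1}A^n$.}
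The invariant logarithmic forms on $\sY$ define a bundle $\sA$ on $\sX$, which is an extension of $\sO$ by $\Omega$. The leading term of a section of order $j$ along the diagonal lies in $H^0(\sX,\Sym^j\sA\otimes\sO(3mA))$. Push this bundle forward to $X$. For $j<j_0\le Rm$, Theorem~\ref{thm:slopes} shows that the resulting torsion-free sheaf has $\mu_{\max}\le4mA^n$ with respect to $A^{n-1}$.

Langer's estimate \cite[Theorem~3.3]{Lan04} states that, for $H$ very ample on the normal variety $X$ and $\mathcal E$ torsion-free of rank $r$ with $\mu_{\max,H}(\mathcal E)\ge0$,
\[
h^0(X,\mathcal E)\le rH^n\binom{\mu_{\max,H}(\mathcal E)/H^n+\log(r+1)+n}{n}.
\]
In our case $\log(r+1)=O(\log m)$. Summing over $j<j_0$ gives
\[
h'\le(1+o(1))\binom{j_0+n}{n+1}\frac{(4m)^nA^n}{n!}.
\]

\step{2}{We have $h\le2h'$.}
Choose eigenvectors $s_1,\dots,s_h$ for $\wh G\times\wh G$ with generically independent $k$-jets. Let $w\ne0$ be the wedge product of their logarithmic $k$-jets. Suppose that $h>2h'$. After a constant change of basis, more than half of the $s_i$ vanish to order at least $j_0$ along the diagonal. So $w$ vanishes along the diagonal to order at least
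\[
\nu:=h(j_0-k)/2>(n+2)hk.
\]

Restrict $w$ to $\{y\}\times\sY$, for $y$ very general with image $x\in X$. We get a nonzero semi-invariant section, of weight at most $2hm$, of an equivariant bundle. This bundle has a filtration whose graded pieces are sums of direct summands of the pullbacks of $\Omega^{\otimes i}$, for $i\le hk$. Take the leading graded component of the section and descend it to $\sX$. This yields a nonzero section of $\Omega^{\otimes i}\otimes\sL$ of order at least $\nu$ at $x$, where $i\le hk$ and $\sL\equiv lA$ with $l\le2hm$.

Blow up $x$, with exceptional divisor $E$ and no new boundary. The canonical class becomes $\wt K+(n-1)E$, and $\sL^{-1}(\nu E)$ embeds in the $i$-th tensor power of the new cotangent bundle. By Theorem~\ref{thm:slopes}, the divisor
\[
lA+i\wt K-\big(\nu-i(n-1)\big)E
\]
is pseudoeffective. Pushing it forward to the blowup of $X$, we find
\[
\nu\le i(n-1)+(l+i/R)\,\tau(A)\le(n-1)hk+3hm\,\tau(A)\le(n+2)hk,
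\]
a contradiction.

For $P_0$, repeat the argument without the factor $\Gm$. The leading terms then lie in $\Sym^j\Omega\otimes\sO(2mA)$, and the exponent of $e$ in Step~1 drops by one.
\end{proof}

\subsection{The first minimum}
If $\eps(M)$ were much larger than $\tau(A)$, Lemma~\ref{lem:wronskian} would force a gap on $Z$. We will rule out the resulting fibration with the following observation.

\begin{lemma}\label{lem:rigid}
In Setting~\ref{setting}, let $\Gamma^\circ$ be a smooth curve, $T$ a variety, and $\Psi:\Gamma^\circ\times T\to Y^\circ$ a morphism such that $\Psi(c,\cdot)$ is dominant for general $c$. Then $\pi\circ\Psi(\cdot,t)$ is constant for all $t$.
\end{lemma}

\begin{proof}
Suppose not. Let $(\overline Y,D)$ be a projective log smooth pair with $D$ reduced and $Y^\circ$ open in $\overline Y\setminus D$. Let $\Gamma$ be the completion of $\Gamma^\circ$. After shrinking $T$, the map $\Psi$ extends to $\Gamma\times T\to\overline Y$, and the preimage of $D$ is a union of components of $(\Gamma\setminus\Gamma^\circ)\times T$. Vector fields along $T$ are therefore logarithmic. So for $\psi=\Psi(\cdot,t)$ with $t$ very general, the bundle $\psi^*T_{\overline Y}(-\log D)$ is generically generated by global sections. In particular its degree is nonnegative.

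In case (I), take a log resolution of $(Y,\Delta_Y)$ with $D=\overline Y\setminus Y^\circ$. The curves $\pi\psi(\Gamma)$ cover $X$ and $\wt K_X$ is big, so the degree is negative by \eqref{eq:crepant}.

In case (II), $Y^\circ$ is the $\Gm$-torsor of a line bundle on an open subset of $X_1$. This line bundle extends to the big line bundle $A'=\lceil\rho^*A\rceil$ on a resolution $\overline X_1$. Take $\overline Y=\PP(\sO\oplus A')$ with its two sections, and let $\phi:\Gamma\to\overline X_1$ be the induced map. Our bundle is then the pullback by $\phi$ of the Atiyah extension of $A'$. As $K_{\overline X_1}$ is pseudoeffective \cite{BDPP13}, its degree is at most zero, so it is trivial. Hence the pulled back Atiyah sequence splits, and $\deg\phi^*A'=0$. This is impossible, because $A'$ is big and the curves $\phi(\Gamma)$ cover $\overline X_1$.
\end{proof}

\begin{proposition}\label{prop:first}
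Assume Setting~\ref{setting}.
\begin{enumerate}
\item If $K_X+\Delta\le A/R$ with $\tau(A)\ll R$, then $\eps(M)\lesssim\tau(A)$.
\item If $K_X+\Delta\le A$, then $\eps(M)\lesssim\eps(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), write $\tau=\tau(A)$ and suppose that $\tau\ll\eps(M)$. As $P$ has only $2n+1$ minima, the pigeonhole principle provides $e$ and $0\le k\le2n+1$ with
\[
\tau\ll e\ll\min(R,\eps(M)),\qquad\lambda_k(P)\ll e\le\lambda_{k+1}(P).
\]
Let $Z\dashrightarrow Q$ be the fibration of Lemma~\ref{lem:gap} and let $W$ be its leaf.

\step{1}{Both maps $p_i:W\to X$ are surjective and generically finite, and $P^n\cdot W\lesssim A^n$.}
Lemmas~\ref{lem:gap} and~\ref{lem:wronskian} give $P^k\cdot W\lesssim e^{k-n}A^n$. Let $k'=\dim p_i(W)$. Apply \eqref{eq:degree} to $p_i(W)\subset X$ and to a very general fiber of $W\to p_i(W)$, which maps finitely to $Y$. We get
\[
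P^k\cdot W\ge(p_i^*A)^{k'}\cdot P^{k-k'}\cdot W\ge\frac{A^n}{n!\,\tau^{n-k'}}\,\eps(M)^{k-k'}.
\]
Thus $(e/\tau)^{n-k'}(\eps(M)/e)^{k-k'}\lesssim1$, which forces $k=k'=n$.

\step{2}{The branch divisor of $p_1:W\to X$ does not move with $W$.}
Write $K_W+\Delta_W=p_1^*(K_X+\Delta)+\sum c_DD$, ignoring the divisors contracted by $p_1$. All $c_D$ are nonnegative. Indeed, a divisor $D$ not in $\Delta_W$ meets $Z^\circ$. So it does not lie over $\lfloor\Delta\rfloor$, and if it lies over a component with coefficient $1-1/a$, then its ramification index is divisible by $a$. By Corollary~\ref{cor:leaf} we have $K_W+\Delta_W\lesssim P/e$. Since $(K_X+\Delta)\cdot A^{n-1}\ge0$, Step~1 gives
\[
\sum c_D\,(p_{1*}D\cdot A^{n-1})\lesssim(P^n\cdot W)/e\lesssim A^n/e.
\]
If $D$ does not lie over $\Supp\Delta$, and is ramified or belongs to $\Delta_W$, then $c_D\ge1$. By \eqref{eq:degree} and $\tau\ll e$, the divisor $p_1(D)$ then contains no very general point. It is therefore defined over the countable field $k_0$ of definition of our data.

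\step{3}{End of the proof of (1).}
Let $\Gamma_0\subset X$ be a complete intersection curve. We choose $\Gamma_0$ and the point $q\in Q$ corresponding to $W$ jointly generic over $k_0$. Then $\Gamma_0$ avoids the images of the contracted divisors of $W$, and the images of the components of codimension at least two of $W^{\rm sing}$ and of the preimage of $Z\setminus Z^\circ$. Remove from $\Gamma_0$ its intersections with $\Supp\Delta$ and with the divisors found in Step~2. This gives a curve $\Gamma_0^\circ$ defined over the field of definition $k_1$ of $\Gamma_0$. Over $\Gamma_0^\circ$, the leaf $W$ is finite \'etale and maps into $Z^\circ$.

As $q$ is generic over $k_1$, the same holds for all fibers over an open subset of $Q$. A family of finite \'etale covers of a fixed curve becomes constant after a generically finite base change $T\to Q$. We thus obtain a curve $\Gamma^\circ\to\Gamma_0^\circ$ and a dominant morphism
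\[
\Gamma^\circ\times T\longrightarrow Z^\circ\cap p_1^{-1}(\Gamma_0^\circ)
\]
over $\Gamma_0^\circ$. After replacing $\Gamma^\circ$ by a cover of an open subset, the map $\Gamma^\circ\to X$ lifts to $Y^\circ$. Such a lift identifies $\Gamma^\circ\times_XZ^\circ$ with $\Gamma^\circ\times Y^\circ$. The resulting morphism $\Gamma^\circ\times T\to Y^\circ$ contradicts Lemma~\ref{lem:rigid}, because $p_2$ is generically finite on $W$.

\step{4}{Proof of (2).}
Since $\eps(M)\le1$, we may assume $\eps(A)\ll1$. By the pigeonhole principle there are $1\le k\le n$ and $R\le1$ with
\[
\lambda_k(A)\lesssim\eps(A),\qquad\lambda_k(A)\ll R\le\lambda_{k+1}(A).
\]
The corresponding leaf $F$, which may be $X$ itself, satisfies $\tau(A|_F)\lesssim\lambda_k(A)$ and $K_F+\Delta_F\lesssim A|_F/R$, by Lemma~\ref{lem:gap} and Corollary~\ref{cor:leaf}. So (1) applies to $F$. The cone attached to $F$ maps birationally onto a subvariety of $Y$ through a very general point, and its polarization is the pullback of $M$. Hence $\eps(M)\lesssim\tau(A|_F)\lesssim\eps(A)$.
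\end{proof}

\subsection{The recursion}

\begin{proposition}\label{prop:recursion}
In Setting~\ref{setting}, suppose that $K_X+\Delta\le A$ and $\delta_{n-1}>0$. Then
\[
\eps(A)\gtrsim\Pi_{n-1}\qquad\text{and}\qquad\min(1,\lambda_{k+1}(M))\lesssim\frac{\eps(A)}{\Pi_{k-1}}\quad(0\le k\le n).
\]
\end{proposition}

\begin{proof}
Write $\eps=\eps(A)$, $\lambda_k=\lambda_k(M)$ and $\bar\lambda_k=\min(1,\lambda_k)$. We know that $\lambda_1\lesssim\eps$. Call $k\in\{1,\dots,n\}$ a \emph{gap} if $\lambda_k\ll\bar\lambda_{k+1}$, and let $F_k$ be the corresponding leaf on $Y$. Let $l$ be the first gap for which $F_l$ is swept out by fibers of $Y\to X_1$. If there is none, put $l=n+1$ and $F_l=Y$.

Let $k<l$ be a gap and $F=F_k$. Then $F\to X$ is generically finite onto its image, so $A|_F$ is big. Since $A$ is trivial on $Y^\circ$, the reduced divisor $\wt\Delta_F$ is big as well. Moreover, $(F,\Delta_F)$ is of general type. In case (I) this follows from \eqref{eq:crepant}. In case (II) it holds because $F$ is not uniruled, so that $K_{\wt F}$ is pseudoeffective. By Corollary~\ref{cor:leaf} we have $K_F+\Delta_F\lesssim M|_F/\bar\lambda_{k+1}$, and by Lemma~\ref{lem:gap} we have $\eps(M|_F)\lesssim\eps$. So Proposition~\ref{prop:boundary} gives $\bar\lambda_{k+1}\lesssim\eps/\delta_{k-1}$.

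If $k$ is not a gap, then $\bar\lambda_{k+1}\lesssim\bar\lambda_k$. As the $\delta_k$ are nonincreasing, we conclude that
\begin{equation}\label{eq:small}
\bar\lambda_{k+1}\lesssim\eps/\delta_{k-1}\qquad(1\le k<l).
\end{equation}

We claim that $\eps\gtrsim\Pi_{l-2}$. This is clear from the above if $\lambda_l\ge1$. Otherwise, \eqref{eq:degree}, Lemma~\ref{lem:gap} and \eqref{eq:small} give
\[
\eps^{l-1}\le A^{l-1}\cdot\pi(F_l)\le M^l\cdot F_l\lesssim\lambda_1\cdots\lambda_l\lesssim\eps^l/\Pi_{l-2}.
\]
The claim implies the first assertion, and the second one for $k\ge l$. For $k<l$, use \eqref{eq:small} and $\lambda_1\lesssim\eps$.
\end{proof}

\begin{corollary}\label{cor:sylvester}
There is an absolute constant $C$ such that $\Pi_n\ge2^{-C2^n}$ for all $n$.
\end{corollary}

\begin{proof}
Assume inductively that $\delta_{n-1}>0$. Consider an $n$-dimensional orbifold of general type and a polarization $L$ with $K_X+\Delta\le L$. On a log resolution, replace the coefficients $1$ by $1-1/a$ with $a$ large. The pair becomes klt and remains of general type, so it has a canonical model \cite{BCHM10}. This model, polarized by its log canonical class $A$, falls under case (I). Since $H^0(mA)$ embeds in $H^0(X,2mL)$, we get $2\eps(L)\ge\eps(A)\gtrsim\Pi_{n-1}$.

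Thus $\delta_n\gtrsim\Pi_{n-1}$, that is, $\Pi_n\ge2^{-p(n)}\Pi_{n-1}^2$ for a universal polynomial $p$. We can take $C=\sum_{j\ge1}p(j)2^{-j}$.
\end{proof}

\section{Finite groups acting on the irreducible factors}\label{sec:groups}

\subsection{The projective case}

\begin{proposition}\label{prop:abelian}
Let $V$ be a projective variety of dimension $n\ge2$ with canonical singularities and $K_V\sim0$, whose tangent sheaf is stable for some ample Cartier divisor $H$. Then every finite abelian subgroup $G\subset\Aut(V)$ has order at most $2^{C2^n}$, where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Among the big $G$-invariant integral Weil divisors on $V$, choose $L$ such that the positive integer $L\cdot H^{n-1}$ is minimal. By Hilbert's Theorem~90, the determinant of a $G$-equivariant sheaf $\mathcal E$ is represented by an invariant divisor. Hence
\begin{equation}\label{eq:minimal}
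L+c_1(\mathcal E)\text{ is big}\quad\Longrightarrow\quad c_1(\mathcal E)\cdot H^{n-1}\ge0.
\end{equation}

On a small $\Q$-factorialization of $V$, a small multiple of $L$ is the log canonical class of a klt pair. So by \cite{BCHM10}, $L$ has an ample model $V\dashrightarrow X_1$. This is a $G$-equivariant birational contraction onto a canonical variety with $K_{X_1}\sim0$. Let $\rho:X_1\to X=X_1/G$ be the quotient, let $\Delta$ be its orbifold branch divisor, and define $A$ so that $\rho^*A$ is the pushforward of $L$. We are in case (II) of Setting~\ref{setting}, with $K_X+\Delta\sim_\Q0$.

\step{1}{Each of $A$, $\rho^*A$ and $P_0$ satisfies $\tau\lesssim1+\eps$.}
Otherwise the polarization in question has $\lambda_k\ll R\le\lambda_{k+1}$ for some $R\gg1$, with $k$ positive and less than the dimension. We get a nontrivial fibration.

For $A$ and $\rho^*A$, it induces a $G$-invariant foliation on $V$, with conormal sheaf $\mathcal E$. Apply Proposition~\ref{prop:foliation} on a common resolution of $V$ and $X_1$, with empty boundary, and push forward to $V$. This gives $-c_1(\mathcal E)\lesssim L/R$, so $L+c_1(\mathcal E)$ is big. By \eqref{eq:minimal}, this contradicts stability.

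For $P_0$, we get in the same way a nonzero proper saturated subsheaf $\mathcal E$ of $\Omega^{[1]}_{V\times V}$ such that $L\boxplus L+c_1(\mathcal E)$ is big. It is invariant under $G\times G$ and under the exchange of factors, since these act on $(Z_0,P_0)$. By \eqref{eq:minimal}, its restriction $\mathcal E'\subset\Omega_V^{[1]}\oplus\sO_V^n$ to a very general slice $V\times\{v\}$ has nonnegative degree. So $\mathcal E'\cap\Omega_V^{[1]}$ and the image of $\mathcal E'$ in $\sO_V^n$ both have degree zero. By stability, the former has rank $n$ or $0$.

If the rank is $n$, then $\mathcal E$ contains the first summand of $\Omega^{[1]}_{V\times V}$, and by symmetry it contains both. If the rank is $0$, then $\mathcal E'$ is a subsheaf of degree zero of $\sO_V^n$, so its reflexive hull is trivial. Stability gives $H^0(V,\Omega_V^{[1]})=0$. Hence $\mathcal E$ lies in the second summand, and by symmetry it is zero. Both conclusions are absurd.

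\step{2}{The case $\eps(A)\gtrsim1$.}
By Step~1 we have $\tau(A)\lesssim\eps(A)$. Lemma~\ref{lem:wronskian} applies to every $e\ge\tau(A)$. For $\tau(A)\le e\le\eps(P_0)$ it reads $e^n\lesssim A^n$, so $\eps(P_0)\lesssim\tau(A)$. Using Step~1 again, we find $\tau(P_0)\lesssim\eps(A)$. Therefore
\[
|G|\,\eps(A)^{2n}\le P_0^{2n}\lesssim\tau(P_0)^{2n}\lesssim\eps(A)^{2n},
\]
and $|G|\lesssim1$.

\step{3}{The case $\eps(A)\ll1$.}
Proposition~\ref{prop:first} gives $\eps(M)<1$. Projecting curves to $X_1$ shows that $\eps(M)\ge\min(1,\eps(\rho^*A))$. So $\eps(\rho^*A)<1$, and $\tau(\rho^*A)\lesssim1$ by Step~1. If a section $\sum_{m\le i\le2m}s_it^i$ of $mM$ has order $\nu$ at a very general point of $Y$, then every $s_i$ has order at least $\nu-m$ at its image. Hence $\tau(M)\le1+2\tau(\rho^*A)\lesssim1$. Proposition~\ref{prop:recursion} thus bounds all the minima of $M$, and
\[
|G|\,\eps(A)^n\le M^{n+1}\lesssim\prod_{k=0}^n\lambda_{k+1}(M)\lesssim\frac{\eps(A)^{n+1}}{\Pi_0\cdots\Pi_{n-1}}.
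\]
We conclude by Corollary~\ref{cor:sylvester}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $G\subset\Aut(V)$ be finite. We first reduce to the projective case. Recall that a compact K\"ahler variety with rational singularities and no reflexive $2$-forms is projective. So if $V$ is not projective, then it is IHS and $G$ fixes the symplectic form. In this case $V\to V/G$ is quasi-\'etale and $V/G$ is $K$-trivial with canonical singularities. By \cite[Theorem~B]{BGL22}, it has a locally trivial deformation over a disk with a projective fiber. The regular loci form a topologically trivial family, and the $G$-cover extends to a locally trivial family of quasi-\'etale $G$-covers \cite[Lemmas~3.7 and~3.8]{BGL22}. Its fibers are IHS by \cite[Corollary~3.10]{BGL22}. So $G$ also acts faithfully on a projective IHS variety of dimension $n$.

A projective ICY or IHS variety has stable tangent sheaf for every polarization \cite[Proposition~8.20]{GKP16a}. The abelian case is thus Proposition~\ref{prop:abelian}.

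In general, we may assume that $G$ is large. By \cite{Sab22}, it has a nilpotent subgroup $S$ of class at most two with $\log|S|\ge c\log|G|/\log\log|G|$, where $c>0$ is absolute. The commutator subgroup $S'$ is abelian and fixes the volume form. So $V\to V/S'$ is quasi-\'etale, and $V/S'$ again satisfies the hypotheses of Proposition~\ref{prop:abelian}. Applying the proposition to $S'$ and to $S/S'$, we get $\log|S|=O(2^n)$. Hence $\log|G|=O(n2^n)$.\qed

\section{Proof of the effective decomposition theorem}\label{sec:proof}

\begin{lemma}\label{lem:product}
Let $T$ be a complex torus and let $V_1,\dots,V_r$ be ICY or IHS varieties. Every automorphism of $T\times\prod V_i$ is the product of an automorphism of $T$ and of isomorphisms $V_i\to V_{\sigma(i)}$, for some permutation $\sigma$.
\end{lemma}

\begin{proof}
The $V_i$ have no reflexive forms of degree $1$ or $\dim V_i-1$, and hence no vector fields. So the fibers of the projection to $T$ are cut out by the global $1$-forms, and the fibers of the projection to $\prod V_i$ are the orbits of the global vector fields. Both are preserved, and we may assume that $T$ is a point.

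Let $\eta_i$ generate the algebra of reflexive forms of $V_i$. A homogeneous form on the product is a polynomial in the $\eta_i$. As $\deg\eta_i\ge2$, the contractions of its monomials with vectors tangent to the various factors have pairwise distinct multidegrees. The kernel of contraction with the form is therefore the sum of those $T_{V_i}$ for which $\eta_i$ does not occur. The maximal proper kernels are the relative tangent sheaves of the projections to the $V_i$. Hence these projections are permuted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \cite[Theorem~A]{BGL22} there is a quasi-\'etale cover $X'=T\times\prod V_i\to X$, with each $V_i$ ICY or IHS. Quasi-\'etale covers of $V_i$ are of the same type, so their degrees are bounded by Theorem~\ref{thm:B}. We may thus assume that no $V_i$ has a nontrivial quasi-\'etale cover. Then all quasi-\'etale covers of $X'$ come from $T$, and we may also assume that $X'\to X$ is Galois, with group $G$.

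Let $V$ be the factor $V_i$ of dimension greater than $n/2$, or a point if there is none. Let $V'$ be the product of the other $V_i$. By Lemma~\ref{lem:product}, $G$ acts separately on $T$, $V$ and $V'$. Let $G_1\triangleleft G$ consist of the elements acting on $T$ by translations and trivially on $V'$. Finite subgroups of $\mathrm{GL}_{2n}(\mathbb Z)$ embed in $\mathrm{GL}_{2n}(\mathbb Z/3)$. So Theorem~\ref{thm:B}, applied to the factors of $V'$, gives
\[
[G:G_1]\le3^{4n^2}\cdot n!\cdot2^{Cn2^{n/2}}.
\]

Let $G_T$ and $G_V$ be the subgroups of $G_1$ acting trivially on $V$ and on $T$, respectively, where the elements of $G_V$ are also required to fix the reflexive forms of $V$. Both are normal in $G$, and so
\[
\wt X:=X'/(G_T\times G_V)=(T/G_T)\times(V/G_V)\times V'
\]
is a Galois quasi-\'etale cover of $X$. The first factor is a torus. The quasi-\'etale covers of $V/G_V$ are the quotients of $V$ by the subgroups of $G_V$, and they all have the same reflexive forms as $V$. So $V/G_V$ is ICY, IHS or a point, and $\wt X$ has the required form.

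The group $G_1/G_V$ embeds in $T\times\C^*$, through its actions on $T$ and on the forms of $V$. Hence $G_1/(G_T\times G_V)$ is abelian. It acts faithfully on $V/G_V$, so its order is at most $2^{C2^n}$ by Theorem~\ref{thm:B}. After enlarging $C$, this proves the upper bound.

For the lower bound we use a standard example; see \cite{ETW22} for refinements. Let $s_0=2$ and $s_{i+1}=s_0\cdots s_i+1$ be Sylvester's sequence. Put $a=s_n-1\ge2^{2^{n-1}}$ and
\[
(a_0,\dots,a_n)=(s_0,\dots,s_{n-1},a),\qquad\text{so that}\quad\sum_i1/a_i=1.
\]
For general hyperplanes $H_0,\dots,H_n$, the pair $(\PP^{n-1},\sum(1-1/a_i)H_i)$ is klt and its log canonical class is torsion of index $a$. Its index one cover $V$ has canonical singularities and a volume form, on which the Galois group $\mathbb Z/a$ acts faithfully. Let $\mathbb Z/a$ act freely on an elliptic curve $E$ by translations. Then $X=(V\times E)/(\mathbb Z/a)$ is projective of dimension $n$ with canonical singularities, and $K_X$ has order $a$. A split quasi-\'etale cover has trivial canonical class. Taking norms, we see that its degree is divisible by $a$.
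\end{proof}

\end{document}
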